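\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{Que}{Question}
\numberwithin{equation}{section}

\def\IN{\mathbb N}\def\IR{\mathbb R}\def\IC{\mathbb C}\def\IZ{\mathbb Z}
\def\F{\mathcal F}\def\M{\mathcal M}\def\B{\mathcal B}
\def\dimnuc{\operatorname{dim}_{\textup{nuc}}}
\def\Xd{X_{\mathrm{disc}}}
\def\diag{\operatorname{diag}}
\def\supp{\operatorname{supp}}

\title{Nuclear dimension of principal groupoid $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
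\begin{document}

\begin{abstract}
Let $G$ be a second countable, amenable, principal \'etale groupoid with finite-dimensional unit space, and let $e$ be the covering dimension of the union of its discrete orbits. We show that every twisted $C^*$-algebra of $G$ has nuclear dimension $e$ or $e+1$. The zero-dimensional case extends the theorem of Guo, Li, Zhang and Zhu on uniform Roe algebras to all amenable principal ample groupoids. It also follows that the crossed product of any free amenable action of a countable group on a $d$-dimensional compact metrizable space has nuclear dimension at most $d+1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}

Nuclear dimension, defined by Winter and Zacharias \cite{WZ10}, extends covering dimension from spaces to $C^*$-algebras. For simple separable algebras satisfying the universal coefficient theorem (UCT), its finiteness is the hypothesis of the classification theorem; see the survey \cite{STW}. Much work has therefore gone into estimating it for algebras that come from geometry and dynamics.

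Uniform Roe algebras, crossed products by free actions, and algebras with a $C^*$-diagonal in the sense of Kumjian \cite{Kum86} all have the form $C^*_r(G;\Sigma)$, where $\Sigma$ is a twist over a principal \'etale groupoid $G$. The standard estimate for second countable $G$ with unit space $X$ is
\[
\dimnuc C^*_r(G;\Sigma)+1\le(\operatorname{dad}G+1)(\dim X+1),
\]
where $\operatorname{dad}$ is the dynamic asymptotic dimension. It is due to Guentner, Willett and Yu \cite{GWY17}, and was extended to twists in \cite{CDGHV,BL23}. Related bounds for free actions of $\IZ^m$ and of finitely generated nilpotent groups appear in \cite{Sza15,SWZ19}. These bounds grow with the large-scale dimension of the orbits, and they give no information when it is infinite.

Recent results remove this dependence in special cases. Glasner and Liu \cite{GL26} showed that free \emph{minimal} actions of amenable groups on finite-dimensional compact metrizable spaces have crossed products of nuclear dimension at most one. Elek and Tim\'ar \cite{ET26} obtained classifiability for \emph{minimal} amenable principal groupoids on the Cantor set; see also Liu, Ma and Wu \cite{LMW26}. Outside the simple case, Guo, Li, Zhang and Zhu \cite[Theorem~1.1]{GLZZ26} proved that the uniform Roe algebra of a bounded geometry space with Property~A has nuclear dimension at most one. Their construction uses arbitrary subsets of the space, obtained from Hall's theorem by a compactness argument. For a general groupoid such choices are not continuous.

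We show that amenability suffices for all principal groupoids with finite-dimensional unit space, and we determine the nuclear dimension to within one. All groupoids are locally compact and Hausdorff. We write $\Xd$ for the set of points of $X$ that are isolated in their own orbit, and we use the convention $\dim\emptyset=0$.

\begin{Thm}\label{thm: main}
Let $G$ be a second countable, amenable, principal \'etale groupoid whose unit space $X$ has finite covering dimension, and let $\Sigma$ be a twist over $G$. Then
\[
\dim\Xd\ \le\ \dimnuc C^*_r(G;\Sigma)\ \le\ \dim\Xd+1 .
\]
\end{Thm}

In dimension zero, second countability can be dropped.

\begin{Cor}\label{cor: ample}
Let $G$ be a principal ample groupoid. Then $\dimnuc C^*_r(G)\le1$ if $G$ is amenable, and $\dimnuc C^*_r(G)=\infty$ otherwise.
\end{Cor}

The coarse groupoid of a bounded geometry space is principal and ample, its reduced $C^*$-algebra is the uniform Roe algebra, and its amenability is Property~A \cite{STY02}. So Corollary~\ref{cor: ample} contains the main theorem of \cite{GLZZ26}. For group actions we obtain a bound that does not involve the group.

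\begin{Cor}\label{cor: actions}
Let a countably infinite group $\Gamma$ act freely and amenably on a finite-dimensional compact metrizable space $X$. Then $\dimnuc(C(X)\rtimes_r\Gamma)\le\dim X+1$, and the nuclear dimension is at most one if no orbit is discrete. If the action is minimal, the crossed product is $\mathcal Z$-stable, and it is a UCT Kirchberg algebra when $\Gamma$ is not amenable.
\end{Cor}

The last assertion answers \cite[Problem~XXXII(2)]{STW} for finite-dimensional spaces; the zero-dimensional case is in \cite{ET26,LMW26}. Theorem~\ref{thm: main} also supplies the converse to a theorem of Evington and Sibbel \cite[Theorem~B]{ES26}, whose stably finite case is due to X.~Li \cite{Li20}.

\begin{Cor}\label{cor: diagonal}
A simple separable nuclear $C^*$-algebra has finite nuclear dimension and satisfies the UCT if and only if it has a $C^*$-diagonal with finite-dimensional spectrum.
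\end{Cor}

A preprint of OpenAI \cite{OAI26} shows that a separable $C^*$-algebra without elementary subquotients has nuclear dimension at most one as soon as its nuclear dimension is finite. That result does not provide finiteness, and we do not use it.

Here is an outline of the proof. We write $1=(1-k)+k$ for a slowly varying function $k$ on $X$ which is \emph{layered}: for each height $t$ not too close to $0$, many copies of $\{k\ge t\}$ fit into the set where $k$ is close to $t$. Section~\ref{sec: matching} proves a matching theorem which turns such fractional statements into continuous, well separated embeddings, with no minimality assumption. In Section~\ref{sec: layered} we choose a layered $k$ so that $1-k$ costs only $\dim\Xd+1$ colors. The set $\{k=1\}$ is used both to cut the orbits into finite tiles and to cut the space of tiles into small pieces away from the discrete orbits. Section~\ref{sec: one color} shows that every slowly varying layered function costs a single color, whatever the dimension of its support. Section~\ref{sec: proof} assembles the theorem and its corollaries.

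\subsection*{Sources of ideas}

From \cite{GLZZ26} we take the plan of giving boundary points distant partners of the same local type, the transfer of operators to these partners, and the rotation in Lemma~\ref{lem: absorption}. Earlier instances of saving colors by a unitary conjugation are \cite{BW19,BGSW22}. Lemma~\ref{lem: three two} is a version of the three-to-two principle of Glasner and Liu \cite{GL26}, extended to ample groupoids in \cite{ET26,LMW26}. Our use of finite families of tilings follows Elek and Tim\'ar \cite{ET26}, and the random ordering in Lemma~\ref{lem: tilings} is Broder's \cite{Bro97}. The passage from Lemma~\ref{lem: three two} to Lemma~\ref{lem: Hall} is modeled on distributed degree splitting \cite{GHKMSU20}. Lemma~\ref{lem: general position} is a general position argument of the kind used in \cite{Lin95,Sza15}.

\section{Topological matching}\label{sec: matching}

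In Sections~\ref{sec: matching}--\ref{sec: one color}, $G$ is as in Theorem~\ref{thm: main} and $X$ is \emph{compact}. We fix a compatible metric $\varrho$ on $X$ and put $d=\dim X$ and $\Delta=2^d$. The arrow from $x$ to $y$ is written $(y,x)$; the topology of $G$ is in general finer than that of $X\times X$. Bisections are identified with partial homeomorphisms of $X$. For $K\subseteq G$ and $C\subseteq X$, put $K[C]=\{y\mid(y,x)\in K\text{ for some }x\in C\}$.

An \emph{entourage} is a compact symmetric set $K\subseteq G$ containing $X$. Its \emph{degree} $\deg K=\max_x\#K[x]$ is finite. A set $U\subseteq X$ is \emph{$K$-separated} if no arrow of $K$ joins two distinct points of $U$. It is \emph{$K$-bounded} if the arrows of $K$ with both ends in $U$ generate a relatively compact subgroupoid. The \emph{multiplicity} of a finite family of sets is the largest number of members with a common point. We use three elementary facts.
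\begin{enumerate}
\item[(T1)] Sets of small enough diameter are $K$-separated, because $K\setminus X$ is compact and $G$ is principal.
\item[(T2)] The following properties pass from compact sets to their sufficiently small neighborhoods: a bound on multiplicity, a bound on degree, being a bisection, being $K$-separated, and an inclusion $K[C]\subseteq V$ with $V$ open.
\item[(T3)] Suppose that $U$ is $K$-bounded, with the generated subgroupoid contained in an entourage $L$, and that $U'$ is $KLK$-bounded. Then $U\cup U'$ is $K$-bounded. Indeed, successive visits to $U'$ of a $K$-chain in $U\cup U'$ are joined by arrows of $KLK$.
\end{enumerate}

Amenability \cite[Section~5.6]{BO08} means that for every entourage $K$ and $\varepsilon>0$ there is a nonnegative $\xi\in C_c(G)$ with
\begin{equation}\label{eq: amenable}
\sum_z\xi(x,z)=1\quad(x\in X),\qquad\sum_z|\xi(x,z)-\xi(y,z)|<\varepsilon\quad((y,x)\in K).
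\end{equation}

A \emph{move} is a compact bisection. A move $\tau$ is \emph{$\delta$-short} if $\varrho(x,\tau x)<\delta$ on its domain. By (T2), every move can be \emph{enlarged} to one defined on a neighborhood of its domain.

\begin{Def}\label{def: domination}
Let $C,V\subseteq X$ and let $n,\delta>0$. We write $C\prec_{n,\delta}V$ if there are an integer $R\ge1$ and a finite family of $\delta$-short moves with ranges in $V$, repetitions allowed, such that each point of $C$ lies in at least $nR$ domains and each point of $X$ lies in at most $R$ ranges.
\end{Def}

This section is devoted to the next two propositions. Together they take the place of \cite[Proposition~2.1]{GLZZ26}.

\begin{Pro}\label{pro: sparsification}
For every entourage $K$ and all $n,\delta>0$, there are compact sets $Z,C$ with $Z\cup C=X$ such that $Z$ is $K$-bounded and $C\prec_{n,\delta}X$.
\end{Pro}

\begin{Pro}\label{pro: matching}
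For every entourage $K$ there is $M\in\IN$ with the following property. Let $C_1,\dots,C_q\subseteq X$ be compact, let $V_1,\dots,V_q\subseteq X$ be open, and suppose that $C_a\prec_{qM,\delta}V_a$ for all $a$. Then for each $a$ there is a finite family of $\delta$-short moves with ranges in $V_a$ such that:
\begin{enumerate}[(1)]
\item the domains of the $a$-th family have union $C_a$ and multiplicity at most $M$;
\item the ranges of all moves in all $q$ families are pairwise disjoint, and their union is $K$-separated.
\end{enumerate}
The moves can be chosen subordinate to any given open cover of $G$.
\end{Pro}

We first record how to calculate with $\prec$.

\begin{Lem}\label{lem: calculus}
\begin{enumerate}[(1)]
\item If $C\prec_{n,\delta}C'$ and $C'\prec_{n',\delta'}V$, then $C\prec_{nn',\delta+\delta'}V$.
\item If $C_a\prec_{n,\delta}V$ for $a=1,\dots,q$, then $\bigcup_aC_a\prec_{n/q,\delta}V$.
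\item If $C$ is compact and $C\prec_{n,\delta}X$, then the same holds for some compact neighborhood of $C$.
\item For every entourage $S$ and $\delta>0$, there are an entourage $S'$, $q\in\IN$ and $\delta'>0$ such that $C\prec_{n,\delta'}V$ implies $S[C]\prec_{n/q,\delta}S'[V]$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), take all compositions of the two families. For (2), repeat each family until all have the same $R$, and take their union. For (3), enlarge the moves using (T2). For (4), write $S$ as a union of moves $\sigma_1,\dots,\sigma_q$, enlarge them to $\sigma_a'$, and let $S'$ contain all $\sigma'_a$. Choose $\delta'$ so that $\sigma'_a$ is defined within distance $\delta'$ of the domain of $\sigma_a$ and sends $\delta'$-close points to $\delta$-close points. If the moves $\tau$ witness $C\prec_{n,\delta'}V$, then the moves $\sigma'_a\tau\sigma_a^{-1}$ witness $\sigma_a[C]\prec_{n,\delta}S'[V]$. Now use (2).
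\end{proof}

\subsection{Constructible sets}

The space $X$ may have no nontrivial clopen subsets. The following lemma provides a substitute. We apply it here with $\pi=\mathrm{id}_X$, and in Section~\ref{sec: layered} with a quotient map.

\begin{Lem}\label{lem: general position}
Let $Z\subseteq X$ be closed, and let $\pi\colon Z\to\Omega$ be a continuous, locally injective map to a compact metrizable space. There is a sequence $(f_n)$ in $C(\Omega,\IR)$ such that $\{f_n\mid n\equiv j\bmod(d+1)\}$ is dense for each $j$, and for every orbit $O$,
\[
\#\{(n,\omega)\in\IN\times\pi(O\cap Z)\mid f_n(\omega)=0\}\le d .
\]
\end{Lem}

\begin{proof}
The density requirement defines a dense $G_\delta$ subset of $C(\Omega,\IR)^{\IN}$. Consider indices $n_0,\dots,n_d$ and moves $\tau_0,\dots,\tau_d$ with a common domain $P$ and ranges in $Z$. Suppose that each $\pi\tau_i$ is injective, and that $\pi\tau_i(P)\cap\pi\tau_l(P)=\emptyset$ whenever $i\ne l$ and $n_i=n_l$. The sequences for which
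\[
(f_{n_i}\pi\tau_i)_{i=0}^d\colon P\to\IR^{d+1}
\]
omits $0$ form an open set. This set is dense. Indeed, since $\dim P\le d$, the displayed map has arbitrarily small perturbations omitting $0$ \cite[Chapter~VI]{HW41}, and by Tietze's theorem they come from small perturbations of the $f_{n_i}$.

As $G$ is second countable, countably many such data account for all $(d+1)$-tuples of distinct elements of the sets $\IN\times\pi(O\cap Z)$. Baire's theorem finishes the proof.
\end{proof}

Fix such a sequence for $\pi=\mathrm{id}_X$. For $0\le j\le d$, call $U\subseteq X$ \emph{$j$-constructible} if, near each $x\in X$, it agrees with a finite Boolean combination of sets $\{f_n\circ\sigma>0\}$, where $n\equiv j\bmod(d+1)$ and $\sigma$ is an open bisection defined near $x$. For each $j$, these sets form a Boolean algebra containing a base of the topology. When only one value of $j$ is involved, we omit it.

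\begin{Lem}\label{lem: boundaries}
\begin{enumerate}[(1)]
\item If a finite family of $j$-constructible sets has multiplicity at most $R$, then the closures have multiplicity at most $\Delta R$.
\item For each $x\in X$ there is $j$ such that $x$ is not on the boundary of any $j$-constructible set.
\end{enumerate}
\end{Lem}

\begin{proof}
The germ at $x$ of $\{f_n\circ\sigma>0\}$ depends only on $(n,\sigma x)$, and it is empty or full unless $f_n(\sigma x)=0$. This happens for at most $d$ pairs $(n,\sigma x)$. Some residue class occurs in none of these pairs, which gives (2). Moreover, the germs at $x$ of $j$-constructible sets form a Boolean algebra with at most $\Delta$ atoms. A set has $x$ in its closure exactly when its germ contains an atom, and in (1) each atom lies in at most $R$ germs.
\end{proof}

A subset of $G$ is \emph{constructible} if it is a finite union of sets $\sigma|_U$, where $\sigma$ is an open bisection and $U$ is constructible with closure in the domain of $\sigma$. These sets are relatively compact, have constructible images in $X$, and are stable under finite unions, differences, products and inverses. Every compact subset of $G$ has arbitrarily small constructible neighborhoods. For a finite set $I$, we regard $X\times I$ as the unit space of $G\times(I\times I)$ and define constructibility slice by slice. A map, relation or graph is constructible if it is given by finitely many constructible sets of arrows. Graphs may have multiple edges.

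Given finitely many constructible objects and a constructible $L\subseteq G$, the stability properties above split $X$ into finitely many constructible sets on each of which the pattern formed by the objects on $L[x]$ is constant. Hence \emph{a rule that decides at $x$ by inspecting this pattern has a constructible outcome}. By (T1), we may break ties using a finite constructible coloring with $K$-separated color classes, for any entourage $K$. In particular, we can make constructible choices in the classes of a constructible equivalence relation. Running the greedy algorithm through the colors gives constructible maximal families of disjoint paths or cycles of bounded length. It also gives constructible proper edge colorings with $2D$ colors for loopless graphs of degree at most $D$. All choices in the next three lemmas are of these kinds.

\begin{Lem}\label{lem: tilings}
For every entourage $K$ and $\varepsilon>0$, there are constructible equivalence relations $E_1,\dots,E_R$ on $X$ and constructible sets $\partial_1,\dots,\partial_R\subseteq X$ of multiplicity at most $\varepsilon R$ such that $K[x]\subseteq E_i[x]$ for $x\notin\partial_i$.
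\end{Lem}

\begin{proof}
Choose $K\subseteq K'\subseteq K''$ with $K'$ constructible and $K''$ an entourage. Take $\xi$ as in \eqref{eq: amenable} for $K''$ and a small tolerance, and let $S$ be an entourage containing its support. Approximate $\xi$ uniformly from below by a constructible step function $\xi'\ge0$ with values in $\frac1N\IZ$, and put $W_x=\{(z,l)\in X\times\IN\mid1\le l\le N\xi'(x,z)\}$. We can arrange that every $W_x$ is nonempty and that
\[
\#(W_x\triangle W_y)\le\frac{\varepsilon}{\deg K''}\,\#(W_x\cup W_y)\qquad((y,x)\in K').
\]
Choose a finite constructible coloring $c$ of $X$ with $SK''S$-separated classes. The labels $(c(z),l)$ are then distinct on each such $W_x\cup W_y$.

Let $i$ run through the linear orders of the finite set of labels, and let $p_i(x)$ be the element of $W_x$ with the least label. Put $E_i=\{(y,x)\mid p_i(x)=p_i(y)\}\subseteq S^2$ and $\partial_i=\{x\mid K'[x]\nsubseteq E_i[x]\}$. For $(y,x)\in K'$, the proportion of orders with $p_i(x)\ne p_i(y)$ is $\#(W_x\triangle W_y)/\#(W_x\cup W_y)$. Summing over $y\in K'[x]$ gives the bound on the multiplicity.
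\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro: sparsification}]
Let $V$ be a constructible set of diameter less than $\delta$. We claim that $V$ has a $K$-bounded subset $U$ with $\overline{V\setminus U}\prec_{n,\delta}X$.

Apply Lemma~\ref{lem: tilings} with $\varepsilon=1/(n\Delta)$, and put $C_0=V$. To define $C_i$, inspect each class $\omega$ of $E_i$, and replace $C_{i-1}\cap\omega$ by $V\cap\partial_i\cap\omega$ if the latter has fewer points. A $K$-chain in $V\setminus C_i$ that meets a modified class stays in that class. Any other $K$-chain in $V\setminus C_i$ lies in $V\setminus C_{i-1}$. By induction, $U=V\setminus C_R$ is $K$-bounded.

Counting in each class gives constructible injections $C_i\to C_{i-1}$ and $C_i\to\partial_i$. Hence there is a constructible injection $C_R\to\partial_i$ for \emph{every} $i$, with image in $V$. Split these $R$ injections into pieces $\sigma|_W$ and take closures. We obtain $\delta$-short moves whose domains cover each point of $\overline{C_R}$ at least $R$ times. By Lemma~\ref{lem: boundaries}~(1), their ranges have multiplicity at most $\Delta\varepsilon R=R/n$. This proves the claim.

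Now partition $X$ into constructible sets $V_1,\dots,V_q$ of diameter less than $\delta$. Apply the claim to them in turn, with $qn$ in place of $n$. At each stage, use an entourage so large that the union of the sets $U_a\subseteq V_a$ obtained so far remains $K$-bounded, by (T3). By Lemma~\ref{lem: calculus}~(2) and (3), the closure of $X\setminus\bigcup_aU_a$ has a compact neighborhood $C\prec_{n,\delta}X$. Let $Z$ be the complement of the interior of $C$.
\end{proof}

\subsection{Matchings and the proof of Proposition~\ref{pro: matching}}

A matching in a bipartite graph is \emph{complete} if it covers every left vertex. As mentioned in the introduction, the next lemma is known for clopen sets. We give a proof for constructible sets.

\begin{Lem}\label{lem: three two}
A constructible bipartite graph with left degrees at least $3$ and right degrees at most $2$ has a constructible complete matching.
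\end{Lem}

\begin{proof}
Discard edges until all left degrees equal $3$. Regard each right vertex of degree $2$ as an edge between left vertices, and each right vertex of degree $1$ as a loop. In the resulting graph $H$, each vertex must take an incident edge, and no edge may be taken twice.

By Lemma~\ref{lem: tilings}, there are constructible equivalence relations $E_1,\dots,E_R$ on the vertices such that each vertex is equivalent to all its neighbors for more than $3R/4$ indices. Let $N$ bound the sizes of all classes. Choose a maximal family of disjoint cycles of length at most $N$, allowing lengths $1$ and $2$, and orient them. A vertex on one of these cycles takes its outgoing edge. A vertex at distance between $1$ and $N$ from the cycles takes an edge leading closer to them.

Let $x$ be any other vertex. None of its edges has been taken. Let $H_i$ consist of the edges of $H$ within classes of $E_i$. The component of $x$ in $H_i$ is a tree, since a cycle in it would meet a chosen cycle. Choose a root in each component of $H_i$ that is a tree. For more than $3R/4$ indices, $x$ is the end closer to the root for at least two of its three edges. So for one of its edges, $x$ is the end closer to the root for more than $R/2$ indices. Let $x$ take such an edge. Its other end cannot have the same property.
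\end{proof}

\begin{Lem}\label{lem: Hall}
\begin{enumerate}[(1)]
\item Let $R\ge1$ be an integer. A constructible bipartite graph with left degrees at least $6R$ and right degrees at most $R$ has a constructible complete matching.
\item Let $Y=X\times J$ with $J$ finite, let $I$ be finite, and let $W\subseteq Y\times I$ be constructible with at least $9^D$ points in each fiber $\{y\}\times I$. Every constructible loopless graph on $W$ of degree at most $D$ has a constructible independent set meeting every fiber.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Suppose first that the left degrees are at least $3^h$ and the right degrees at most $2^h$. Split each left vertex into $3^{h-1}$ vertices of degree at least $3$, and each right vertex into $2^{h-1}$ vertices of degree at most $2$. Lemma~\ref{lem: three two} gives a subgraph satisfying the same assumption for $h-1$. By induction, there is a constructible complete matching in this case.

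Next we claim that a graph with left degrees at least $2D+2$ and right degrees at most $2R'$ has a constructible subgraph with left degrees at least $D$ and right degrees at most $R'$. After discarding edges, split each left vertex into $D+1$ copies of degree $2$, and each right vertex into $R'$ copies of degree at most $2$. Call the new graph $H$. Choose $h$ with $2^h\ge D+1$, and put $\ell=3^h$. Take a maximal family of disjoint paths in $H$, each containing exactly $\ell$ left copies.

Join each of these paths to the original left vertices, with one edge for each copy on the path. In this auxiliary graph, paths have degree $3^h$ and original vertices have degree at most $2^h$. By the first paragraph, we can select one left copy on each path so that at most one copy of each original vertex is selected. Delete the selected copies from $H$. By maximality, every path of $H$ with $10\ell$ vertices contains a member of the family, so the remaining components have fewer than $10\ell$ vertices. In each of them the left degrees are $2$ and the right degrees at most $2$, so Hall's theorem gives a complete matching. The union of these matchings proves the claim.

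By the claim and induction on $h$, left degrees at least $3\cdot2^h-2$ and right degrees at most $2^h$ suffice for a constructible complete matching. Take $R\le2^h<2R$.

(2) Color the edges properly with $2D$ colors, and fix one color. Form a bipartite graph whose left vertices are the fibers, and whose right vertices are the edges of this color together with the points they do not cover. Each point of $W$ gives an edge from its fiber to the right vertex containing it. Split the fibers into triples and apply Lemma~\ref{lem: three two}. We obtain a subset of $W$ with at least $3^{2D-1}$ points in each fiber and no edge of this color. Repeat with the other colors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro: matching}]
Put $D=\Delta\deg K$. Choose disjoint finite sets $I_d,I_{d-1},\dots,I_0$, in this order, such that
\[
\#I_j\ge d\Delta D+9^{D_j},\qquad\text{where }D_j=D+D^2\,\#I_{>j}\text{ and }I_{>j}=\textstyle\bigcup_{l>j}I_l .
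\]
Let $I=\bigcup_jI_j$ and $M=6\Delta\,\#I$.

\emph{Step 1: Candidates.} We may assume that the $q$ families given by the hypothesis have the same $R$. Enlarge their moves to $0$-constructible bisections whose closures still satisfy Definition~\ref{def: domination}. Let $C'_a\supseteq C_a$ be the set of points in at least $qMR$ domains of the $a$-th family. We get a constructible bipartite graph from $\bigsqcup_aC_a'$ to $X$ with left degrees at least $qMR$ and right degrees at most $qR$. Splitting the left vertices and applying Lemma~\ref{lem: Hall}~(1) gives a constructible injection $(\bigsqcup_aC'_a)\times I\to X$ along its edges.

Partition each $C'_a$ into finitely many constructible pieces on which every label in $I$ acts by a single enlarged move. Take the pieces so small that the restrictions to their closures are subordinate to the given cover. Intersect the closure of each piece with the corresponding $C_a$, and let $P$ be the disjoint union of the resulting sets. It is a compact subset of $Y=X\times J$ for some finite $J$. The moves define a map $\tau\colon P\times I\to X$. By Lemma~\ref{lem: boundaries}~(1), $\tau$ is at most $\Delta$-to-one, and so is the natural surjection $P\to\bigsqcup_aC_a$.

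Call distinct $v,w\in P\times I$ \emph{adjacent} if $(\tau v,\tau w)\in K$. This is a compact graph of degree at most $D$. It suffices to find a compact independent subset of $P\times I$ meeting every fiber $\{p\}\times I$, since the restrictions of $\tau$ to its slices are then the required moves.

\emph{Step 2: One selection for each Boolean algebra.} We construct $j$-constructible sets $S_j\subseteq Y\times I_j$, for $j=0,\dots,d$, such that:
\begin{enumerate}[(a)]
\item $S_j$ meets every fiber;
\item no two points of $S_0\cup\dots\cup S_j$ are adjacent;
\item for each $p\in P$, at most $\Delta$ points of $\overline{S_j}$ have a neighbor in $\{p\}\times I_{>j}$.
\end{enumerate}
Suppose that $S_i$ has been constructed for $i<j$. The points of $P\times I_j$ with a neighbor in $\bigcup_{i<j}\overline{S_i}$ form a compact set. By (c), it has at most $d\Delta D$ points in each fiber. By (T2), it has a $j$-constructible neighborhood $N_j$ with the same bound.

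Define a graph $H_j$ on $P\times I_j$ by joining distinct points if they are adjacent, or if both have a neighbor in the same set $\{p\}\times I_{>j}$. It is compact and has degree at most $D_j$. By (T2), it has a neighborhood $H_j'$ which is a $j$-constructible loopless graph on $Y\times I_j$ with the same degree bound. Lemma~\ref{lem: Hall}~(2) gives an $H'_j$-independent set $S_j\subseteq(Y\times I_j)\setminus N_j$ satisfying (a), and (b) follows.

If (c) failed, $\overline{S_j}$ would contain $\Delta+1$ points pairwise joined in $H_j$. Choose open bisections $\sigma_0,\dots,\sigma_\Delta$ taking one point $x\in X$ to these points. Choose a small $j$-constructible neighborhood $U$ of $x$ such that $\sigma_0y,\dots,\sigma_\Delta y$ are pairwise joined in $H'_j$ for all $y\in U$. The sets $U\cap\sigma_l^{-1}(S_j)$ are then pairwise disjoint, and all have $x$ in their closure. This contradicts Lemma~\ref{lem: boundaries}~(1).

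\emph{Conclusion.} The set $(P\times I)\cap\bigcup_j\operatorname{int}S_j$ is relatively open and independent. By (a) and Lemma~\ref{lem: boundaries}~(2), it meets every fiber over $P$. Since $P$ is compact, so does one of its compact subsets.
\end{proof}

\section{Layered partitions of unity}\label{sec: layered}

Put $A=C^*_r(G;\Sigma)$ and $e=\dim\Xd$. We regard $C_c(G;\Sigma)$ as the compactly supported continuous sections of the line bundle of $\Sigma$. For each orbit $O$, the regular representation at a point of $O$ acts on $\ell^2(O)$. Functions on $X$ act diagonally, and a section $T$ acts by a matrix with entries of modulus $|T(y,x)|$. These representations determine the norm of $A$, and we suppress them from the notation.

Let $T$ be a contraction whose matrix is supported in an entourage $K$. Let $(f_z)$ be real functions with $\sum_z|f_z(x)-f_z(y)|^2\le\eta^2$ for $(y,x)\in K$. Applying the Cauchy--Schwarz inequality to each row, as in \cite[Lemma~3.10]{GLZZ26}, gives
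\begin{equation}\label{eq: commutator}
\sum_z\|[T,f_z]u\|^2\le(\eta\deg K)^2\|u\|^2\qquad(u\in\ell^2(O)).
\end{equation}

\begin{Def}\label{def: layered}
Let $k\colon X\to[0,1]$ be continuous.
\begin{enumerate}[(1)]
\item $k$ is \emph{$(K,\eta)$-flat} if $|k(x)-k(y)|\le\eta$ for $(y,x)\in K$.
\item $k$ is \emph{$(\gamma,n,\delta)$-layered} if $\{k\ge t\}\prec_{n,\delta}\{|k-t|\le\gamma\}$ for every $t\in[\gamma,1]$.
\item For a finite set $\F\subseteq A$ and $\varepsilon>0$, $k$ is \emph{$p$-colorable for $(\F,\varepsilon)$} if there are finite-dimensional $C^*$-algebras $\M_1,\dots,\M_p$, completely positive contractive (c.p.c.) maps $\psi_i\colon A\to\M_i$ and c.p.c.\ order zero maps $\varphi_i\colon\M_i\to A$ with $\|\sum_i\varphi_i\psi_i(T)-kT\|<\varepsilon$ for $T\in\F$.
\end{enumerate}
\end{Def}

By definition \cite{WZ10}, $\dimnuc A\le p-1$ if and only if the constant function $1$ is $p$-colorable for all $(\F,\varepsilon)$.

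\begin{Pro}\label{pro: layered}
Let $\F\subseteq C_c(G;\Sigma)$ be a finite set of contractions, let $K$ be an entourage, and let $\varepsilon,\eta,\gamma,n,\delta>0$. There is a $(K,\eta)$-flat, $(\gamma,n,\delta)$-layered function $k$ such that $1-k$ is $(e+1)$-colorable for $(\F,\varepsilon)$.
\end{Pro}

\subsection{The constructions}

The first lemma produces the sets on which $k$ will take its intermediate values. We use it twice.

\begin{Lem}\label{lem: levels}
Let $S,L$ be entourages, $m\in\IN$ and $n,\delta>0$. There are $n',\delta'>0$ with the following property. For every compact $C\prec_{n',\delta'}X$, there are compact sets $P_1,\dots,P_m$ and compact neighborhoods $C^+,P_1^+,\dots,P_m^+$ of $C,P_1,\dots,P_m$ such that the $P_j^+$ are pairwise disjoint, their union is $L$-separated, and
\[
S[C^+\cup P^+_{j+1}\cup\dots\cup P^+_m]\prec_{n,\delta}P_j\qquad(1\le j\le m).
\]
\end{Lem}

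\begin{proof}
Let $M$ be given by Proposition~\ref{pro: matching} for $L$. Let $S',q$ and $\delta_1\le\delta/2$ be given by Lemma~\ref{lem: calculus}~(4) for $S$ and $\delta/2$. Choose integers $n_j\ge mn$ with $n_l\ge mnqMn_j$ for $l<j$, and put $N=M\sum_jn_j$.

Given $C$, put $C_m=S[C^+]$ and $C_{j-1}=S'[C_j^+]$, where each $+$ denotes a compact neighborhood. Then $C_m\subseteq\dots\subseteq C_1$. Applying Lemma~\ref{lem: calculus}~(3) and (4) $m$ times, we find $n',\delta'$, independent of $C$, for which the neighborhoods can be chosen with $C_1\prec_{N,\delta_1}X$.

Apply Proposition~\ref{pro: matching} to the list in which $C_j$ occurs $n_j$ times. Let $P_j$ be the union of the ranges belonging to the copies of $C_j$, so that $C_j\prec_{n_j,\delta_1}P_j$. Enlarge these moves slightly, and let $P_j^+$ be the union of the enlarged ranges. By (T2), we can keep the moves $\delta_1$-short, their ranges disjoint with $L$-separated union, and their domains inside $C_j^+$ with multiplicity at most $Mn_j$.

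The inverse moves show that $P_j^+\prec_{1/(Mn_j),\delta_1}C_j^+$. Hence, for $l<j$,
\[
S[P_j^+]\prec_{1/(qMn_j),\delta/2}C_{j-1}\subseteq C_l\prec_{n_l,\delta_1}P_l,
\]
so $S[P_j^+]\prec_{mn,\delta}P_l$. Also $S[C^+]\subseteq C_l\prec_{mn,\delta}P_l$. Lemma~\ref{lem: calculus}~(2) concludes the proof.
\end{proof}

\begin{Lem}\label{lem: first cut}
Let $K$ be an entourage, $m\in\IN$ and $\eta,n,\delta>0$. There is a $(K,\eta)$-flat function $k_0$ such that $\supp(1-k_0)$ is $K$-bounded and $\{k_0>j/m\}\prec_{n,\delta}\{k_0=j/m\}$ for $1\le j\le m$.
\end{Lem}

\begin{proof}
Choose an integer $w\ge3/\eta$ and an entourage $S$ which is a neighborhood of $K^w$. If $C^+$ is a neighborhood of a compact set $C$, then some $(K,1/w)$-flat function equals $1$ on $C$ and vanishes outside $S[C^+]$. To see this, note that $S[C^+]$ is a neighborhood of $K^w[C]$. By (T2), there are compact sets $C=Z_0,Z_1,\dots,Z_w\subseteq S[C^+]$ with $K[Z_{i-1}]\subseteq\operatorname{int}Z_i$. Take the average of $w$ Urysohn functions, the $i$-th equal to $1$ on $K[Z_{i-1}]$ and to $0$ outside $Z_i$.

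Let $n',\delta'$ be given by Lemma~\ref{lem: levels} for $S$, $L=SKS$, $m$, $n$ and $\delta$. By Proposition~\ref{pro: sparsification}, $X=Z\cup C$ with $Z$ compact and $KS^2K$-bounded, and with $C$ compact and $C\prec_{n',\delta'}X$. Take $C^+,P_j,P_j^+$ from Lemma~\ref{lem: levels}. Let $a$ and $b_j$ be the flat functions just described for $C\subseteq C^+$ and $P_j\subseteq P_j^+$. Put
\[
k_0=\Bigl(1-\sum_jb_j\Bigr)a+\sum_j\frac jm\,b_j .
\]
No arrow of $K$ joins $S[y]$ to $S[y']$ for distinct $y,y'\in\bigcup_jP_j^+$. So $k_0$ takes values in $[0,1]$ and is $(K,3/w)$-flat. For the same reason, $U=S[\bigcup_jP_j^+]$ is $K$-bounded, with generated subgroupoid in $S^2$. The support of $1-k_0$ lies in $Z\cup U$, which is $K$-bounded by (T3). Finally, $k_0=j/m$ on $P_j$, and $\{k_0>j/m\}\subseteq S[C^+\cup P^+_{j+1}\cup\dots\cup P^+_m]$.
\end{proof}

\subsection{The space of tiles and the proof of Proposition~\ref{pro: layered}}

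\begin{proof}[Proof of Proposition~\ref{pro: layered}]
We may assume that $n\ge1$, that $K$ contains the supports of the elements of $\F$, and that $\sqrt\eta\deg K<\varepsilon/2$. Choose an integer $m\ge4/\gamma$. Let $k_0$ be given by Lemma~\ref{lem: first cut} for $K$, $m$, $\eta$, $2mn$ and $\delta/2$. Put $h=1-k_0$ and $Z=\supp h$.

The arrows of $K$ with both ends in $Z$ generate an equivalence relation $E$ on $Z$. Its classes, which we call \emph{tiles}, have size at most some $N_E$. Thus $E$ is a finite power of a compact set, and is compact. Consequently $\Omega=Z/E$ is compact and metrizable. The quotient map $\pi\colon Z\to\Omega$ is locally injective by (T1). We regard a function $\theta\in C(\Omega)$ as a function on $Z$, extended by $0$ to $X$. The product $\theta h$ is continuous on $X$.

\emph{Step 1: Colors from covers of $\Omega$.} This step is the usual argument for $C(\Omega)$-algebras; compare \cite{Car11}. The continuous sections vanishing outside $E$ form a $C^*$-subalgebra $B\subseteq A$, on which $C(\Omega)$ acts by central multipliers. For $T\in\F$, it contains $T_h=h^{1/2}Th^{1/2}$, and $\|T_h-hT\|<\varepsilon/2$ by \eqref{eq: commutator}.

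Let $b_\omega$ be the restriction of $b\in B$ to $\ell^2(\omega)$, so that $\|b\|=\sup_\omega\|b_\omega\|$. The function $\omega\mapsto\|b_\omega\|$ is upper semicontinuous. Indeed, suppose that $x'\to x$ in $Z$. By compactness of $E$, the tile of $x'$ is eventually contained in the translate of the tile of $x$ along fixed bisections, and the matrix of $b$ on that translate converges to $b_{\pi(x)}$.

The algebra $B_\omega=\{b_\omega\mid b\in B\}$ is finite-dimensional. Its cone is projective \cite{Lor97}, so its identity map lifts to a c.p.c.\ order zero map $\varphi_\omega\colon B_\omega\to B$. By Arveson's theorem, $b\mapsto b_\omega$ extends to a c.p.c.\ map $\psi_\omega\colon A\to B_\omega$. The set of $\omega'$ with $\|(\varphi_\omega\psi_\omega(T_h)-T_h)_{\omega'}\|<\varepsilon/2$ for all $T\in\F$ is an open neighborhood of $\omega$. Call a subset of $\Omega$ \emph{small} if it lies in one of these neighborhoods. Call it \emph{good} if it is covered by $e+1$ finite families, each consisting of pairwise disjoint small open sets.

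Suppose that $\theta\colon\Omega\to[0,1]$ is continuous and has good support. Write $\theta=\sum_\alpha\theta_\alpha$ subordinate to such a cover, with $\theta_\alpha\ge0$ supported in the neighborhood of $\omega(\alpha)$. For each of the $e+1$ families, consider the maps
\[
a\mapsto\bigl(\psi_{\omega(\alpha)}(h^{1/2}ah^{1/2})\bigr)_\alpha,\qquad(b_\alpha)_\alpha\mapsto\sum_\alpha\theta_\alpha\varphi_{\omega(\alpha)}(b_\alpha),
\]
where $\alpha$ runs through that family. The first is c.p.c.\ and the second is c.p.c.\ of order zero. The sum of the $e+1$ compositions sends $T\in\F$ to within $\varepsilon/2$ of $\theta T_h$. Hence $\theta h$ is $(e+1)$-colorable for $(\F,\varepsilon)$.

\emph{Step 2: A thin set with good complement.} Let $(f_i)$ be given by Lemma~\ref{lem: general position} for $\pi$, and call the sets $\{f_i>0\}\subseteq\Omega$ \emph{generic}. Every closed subset of $\Omega$ has arbitrarily small generic neighborhoods. The preimage of the boundary of a generic set meets each orbit in at most $dN_E$ points. Cover $\Omega$ by small generic sets $W_1,\dots,W_p$, and put $N_0=(p+1)(d+1)N_E$.

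Choose $\delta_1\le\delta/2$ so that $|k_0(x)-k_0(y)|\le1/m$ when $\varrho(x,y)<\delta_1$. Let $S$ be an entourage which is a neighborhood of $E$. Let $n',\delta'$ be given by Lemma~\ref{lem: levels} for $S$, $L=S^2$, $m$, $2mn+N_0$ and $\delta_1$. Fix an integer $N\ge n'\Delta N_0$.

Let $Y$ be the set of $x\in Z$ whose orbit has fewer than $N$ points in the open $\delta'$-ball about $x$. It is closed because $G$ is \'etale, and it lies in $\Xd$. As $\pi$ is locally injective, $\pi(Y)$ is a finite union of homeomorphic images of compact subsets of $Y$. The closed sum theorem gives $\dim\pi(Y)\le e$. By Ostrand's theorem \cite{Eng95}, $\pi(Y)$ is covered by $e+1$ finite families of pairwise disjoint small closed sets. Enlarging these, we see that $\pi(Y)$ has a good generic neighborhood $W$. Put
\[
D_0=\partial W\cup\bigcup_{i=1}^p(\partial W_i\setminus W),\qquad D=\pi^{-1}(D_0).
\]
The set $\Omega\setminus D_0$ is good. Indeed, it is covered by $W$ and the sets $W_i\setminus(\overline W\cup\bigcup_{l<i}\overline{W_l})$. The latter are small, open, pairwise disjoint and disjoint from $W$. They can therefore be added to one of the families covering $W$, once those families have been intersected with $W$.

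The compact set $D$ misses $Y$ and meets each orbit in at most $N_0$ points. Near each point of $D$ there are $N$ $\delta'$-short moves with disjoint ranges. Partition $X$ into sufficiently small constructible sets, and use $N$ such moves on the intersection of $D$ with the closure of each piece. Each point of $D$ lies in at least $N$ domains. By Lemma~\ref{lem: boundaries}~(1), each point of $X$ lies in at most $\Delta N_0$ ranges. Thus $D\prec_{n',\delta'}X$.

\emph{Step 3: The second cut.} Apply Lemma~\ref{lem: levels} to $D$, obtaining $D^+,P_j,P_j^+$, and put $C_j=S[D^+\cup P^+_{j+1}\cup\dots\cup P_m^+]$. Consider moves $\tau$ and an integer $R$ witnessing $C_j\prec_{2mn+N_0,\delta_1}P_j$. The compact sets $\tau^{-1}(D)$ have multiplicity at most $N_0R$, and this remains true with $D$ replaced by a small open neighborhood. Removing that neighborhood from the ranges gives a compact set $Q_j\subseteq P_j\setminus D$ with $C_j\prec_{2mn,\delta_1}Q_j$.

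Choose a continuous $\alpha\colon\Omega\to[0,1]$ which equals $1$ near $D_0$ and which, as a function on $Z$, vanishes outside $D^+$ and on every $Q_j\cap Z$. Choose continuous $\beta_j\colon\Omega\to[0,1]$ which equal $1$ on $Q_j\cap Z$ and vanish outside $S[P_j^+]$. This is possible because $S[P_j^+]$ is a neighborhood of $E[Q_j\cap Z]$. Put
\[
\rho=\max\Bigl\{\alpha,\frac1m\beta_1,\dots,\frac mm\beta_m\Bigr\},\qquad k=k_0+\rho h .
\]
By Step~1, $1-k=(1-\rho)h$ is $(e+1)$-colorable for $(\F,\varepsilon)$. If $(y,x)\in K$, then either $x,y\in Z$ and $\rho(x)=\rho(y)$, or $h$ vanishes at one of the two points. In both cases $|k(x)-k(y)|\le\eta$.

\emph{Step 4: $k$ is layered.} The sets $S[P_j^+]$ are disjoint, so $\rho=j/m$ on $Q_j\cap Z$. Therefore $k=k_0+\frac jmh$ on all of $Q_j$. Moreover, $\{\rho>j/m\}\subseteq C_j$. Fix $t=l/m$ with $1\le l\le m$, and put
\[
V=\bigl\{|k-t|\le\tfrac2m\bigr\},\qquad U_j=\bigl\{\rho>\tfrac jm\bigr\}\cap\bigl\{|k_0+\tfrac jmh-t|\le\tfrac1m\bigr\}.
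\]
The function $k_0+\frac jmh=\frac jm+(1-\frac jm)k_0$ varies by at most $1/m$ along a $\delta_1$-short move. So every such move into $Q_j$ takes the points of $U_j$ in its domain into $V$. Restricting the moves to the preimage of $V$, we get $U_j\prec_{2mn,\delta/2}V$.

Since $\{k_0=t\}\subseteq V\cup U_1$, Lemma~\ref{lem: calculus}~(2) gives $\{k_0=t\}\prec_{1/2,\delta/2}V$. By the choice of $k_0$, it follows that $\{k_0>t\}\prec_{mn,\delta}V$. Now suppose that $k_0(x)\le t$ and $k(x)>t+1/m$. For the least $j\ge1$ with $k_0(x)+\frac jmh(x)>t$, we have $k_0(x)+\frac jmh(x)\le t+1/m<k(x)$. Hence $x\in U_j$ and $j<m$. Consequently,
\[
\{k>t+\tfrac1m\}\subseteq\{k_0>t\}\cup U_1\cup\dots\cup U_{m-1}\prec_{n,\delta}V .
\]
Given $s\in[\gamma,1]$, choose $l\ge1$ with $(l+1)/m<s\le(l+2)/m$. Then $\{k\ge s\}\prec_{n,\delta}\{|k-s|\le4/m\}$, and $4/m\le\gamma$.
\end{proof}

\section{One color for a layered function}\label{sec: one color}

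\begin{Pro}\label{pro: one color}
Let $\F\subseteq C_c(G;\Sigma)$ be a finite set of self-adjoint contractions, and let $\varepsilon>0$. There are an entourage $K$ and $\eta,\gamma,n,\delta>0$ such that every $(K,\eta)$-flat, $(\gamma,n,\delta)$-layered function is $1$-colorable for $(\F,\varepsilon)$.
\end{Pro}

We will build an element $g$ of a matrix algebra over $A$ which visibly costs one color. We then show that $k\oplus g$ is approximately unitarily equivalent both to $g$ and to $k$. Both equivalences come from the next lemma, a graded form of the rotation in \cite[Lemma~3.8]{GLZZ26}. For fixed $m$, we write $t_j=j/m$.

\begin{Lem}\label{lem: absorption}
For $m\in\IN$ and $\varepsilon>0$, there is $\eta_0>0$ with the following property. Let $a,b$ be orthogonal positive contractions in a unital $C^*$-algebra $B$, and let $v_1,\dots,v_m\in B$ be contractions with
\[
av_j=0,\qquad bv_j=t_jv_j,\qquad v_j^*v_l=0\ \ (j\ne l),\qquad v_j^*v_j(a-t_j)_+=(a-t_j)_+ .
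\]
Then there is a unitary $U\in B$ such that $\|U^*(a+b)U-b\|\le2/m$, and $\|[U,T]\|<\varepsilon$ for every self-adjoint contraction $T$ whose commutators with $a,v_1,\dots,v_m$ have norm less than $\eta_0$.
\end{Lem}

\begin{proof}
Define a path $u\colon[0,1]\to U(m+1)$, with coordinates indexed by $0,\dots,m$, as follows. Put $u=1$ on $[0,t_1]$. For $t\in[t_j,t_{j+1}]$ with $1\le j<m$, let $u(t)$ be $u(t_j)$ times the rotation through $\frac\pi2(mt-j)$ in the coordinates $j-1$ and $j$. We have
\[
u(t_j)^*\diag(t,t_1,\dots,t_m)u(t_j)=\diag(t_1,\dots,t_{j-1},t,t_j,\dots,t_m),
\]
and the last rotation mixes only the entries $t$ and $t_j$. Therefore
\begin{equation}\label{eq: rotation}
\|u(t)^*\diag(t,t_1,\dots,t_m)u(t)-\diag(0,t_1,\dots,t_m)\|\le2/m\qquad(0\le t\le1).
\end{equation}
The $j$-th row and column of $u(t)-1$ vanish for $t\le t_j$. Put $v_0=1$ and
\[
U=1+\sum_{j,l=0}^mv_j\,(u_{jl}-\delta_{jl})(a)\,v_l^* .
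\]

Represent $B$ faithfully, and let $H_j$ be the closed range of $(a-t_j)_+$, for $0\le j\le m$. The map $J(x_0,\dots,x_m)=\sum_jv_jx_j$ is an isometry on $\bigoplus_jH_j$. It intertwines $\diag(a,t_1,\dots,t_m)$ with $a+b$, and $\diag(0,t_1,\dots,t_m)$ with $b$. By the vanishing of rows and columns, $u(a)$ restricts to a unitary on $\bigoplus_jH_j$, and $U=1+J(u(a)-1)J^*$. On the orthogonal complement of the range of $J$, we have $U=1$ and $a=0$. So $U$ is unitary, and \eqref{eq: rotation} gives the first estimate. The second follows by approximating the functions $u_{jl}$, which depend only on $m$, by polynomials.
\end{proof}

\subsection{The constructions}

Fix $\F$ as in Proposition~\ref{pro: one color}. Let $K_0$ be an entourage containing the supports of its elements, and put $\kappa=\deg K_0$. Let $m$ be a large integer, put $\gamma=1/(24m)$, and let $0<\eta\le\gamma$. Take $\xi$ as in \eqref{eq: amenable} for $K_0$ and $\eta^2$, and put $\xi_y=\xi(\cdot,y)^{1/2}$.

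\emph{Local models.} Choose an integer $w\ge1/\eta$. For $z\in X$, consider the finite sets
\[
F^0=\{z\}\cup\{x\mid(x,z)\in\supp\xi\},\qquad F^1=K_0^w[F^0],\qquad F=K_0[F^1].
\]
Define $\beta(x)=(1-\operatorname{dist}(x,F^0)/w)_+$ on $F$, using the path distance of $K_0$. Then $\beta=1$ on $F^0$, $\beta=0$ outside $F^1$, and $\beta$ varies by at most $\eta$ along $K_0$. We view $\beta$ as a diagonal matrix in $M_F(\IC)$.

For $x\in F$, choose relatively compact open bisections $\sigma_x$ with $\sigma_xz=x$, with a common domain $V$ and disjoint ranges. After shrinking $V$, there are contractions $s_x\in C_c(G;\Sigma)$, each supported on a bisection and of modulus $1$ on $\sigma_x$. For $y\in V$ with orbit $O$, let $s(y)\colon\IC^F\to\ell^2(O)$ be the isometry sending the $x$-th basis vector to $s_x\delta_y$.

Since $\supp\xi$ and $K_0$ are compact and sections are continuous, we can shrink $V$ so that for all $y\in V$ and $T\in\F$:
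\begin{itemize}
\item $\xi_y$ is supported in $\{\sigma_xy\mid x\in F^0\}$;
\item $K_0[\sigma_xy]\subseteq\{\sigma_{x'}y\mid x'\in F\}$ for $x\in F^1$;
\item $\|s(y)^*Ts(y)-s(z)^*Ts(z)\|\le\eta$.
\end{itemize}
Choose finitely many points $z_i$, $i\in I$, whose neighborhoods $V_i$ cover $X$, and attach the index $i$ to the corresponding objects. For $a\in A$, put $a_i=s_i(z_i)^*as_i(z_i)\in M_{F_i}(\IC)$. The last two conditions give
\begin{equation}\label{eq: local}
\|(Ts_i(y)-s_i(y)T_i)u\|\le\eta\|u\|\qquad(T\in\F,\ y\in V_i,\ u\in\IC^{F_i^1}).
\end{equation}

\emph{The constants.} Choose a partition of unity $(\mu_i)$ subordinate to $(V_i)$, and compact neighborhoods $V'_i\subseteq V_i$ of $\supp\mu_i$. Choose $\delta>0$ so that the $\delta$-neighborhood of each $V_i'$ lies in $V_i$. Let $S$ be an entourage containing all $\sigma_{i,x}$. Put $K=S^2$ and $n=m^2M\,\#I$, where $M$ is given by Proposition~\ref{pro: matching} for $K$.

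\emph{The element $g$.} Let $k$ be $(K,\eta)$-flat and $(\gamma,n,\delta)$-layered. For $1\le j\le m$, put
\[
C_{j,i}=V'_i\cap\{k\ge t_j-3\gamma\}.
\]
Choose continuous functions $\lambda_{j,i}\colon X\to[0,1]$ which vanish outside $C_{j,i}$ and equal $1$ on $\supp\mu_i\cap\{k\ge t_j-2\gamma\}$.

Let $B$ be the algebra of matrices over $A$ indexed by $\{0\}\sqcup\{(j,i,x)\mid1\le j\le m,\ i\in I,\ x\in F_i\}$. For each orbit $O$, it acts on $\ell^2(O)\oplus\bigoplus_{j,i}\ell^2(O)\otimes\IC^{F_i}$. We identify $A$ with the corner $PBP$ at the index $0$. Put
\[
g=0\oplus\bigoplus_{j,i}t_j\lambda_{j,i}\otimes\beta_i,\qquad\widehat T=T\oplus\bigoplus_{j,i}1\otimes T_i\quad(T\in\F).
\]
By \eqref{eq: commutator}, the commutators of $\widehat T$ with $k$ and with $g$ have norm at most $\kappa\eta$.

\subsection{Estimates and the proof of Proposition~\ref{pro: one color}}

\begin{Lem}\label{lem: equivalence}
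If $\eta$ is small enough in terms of $m$ and $\kappa$, then there is a unitary $U\in B$ with $\|U^*gU-k\|\le6/m$ and $\|[U,\widehat T]\|\le1/m$ for all $T\in\F$.
\end{Lem}

\begin{proof}
\emph{Step 1: $g$ absorbs $k$.} Let $c_j$ be $0$ on $[0,t_j-\gamma]$, $1$ on $[t_j,1]$ and linear in between. Let $v_j\in B$ have the entries
\[
\mu_i^{1/2}\,\xi(\sigma_{i,x}\,\cdot\,,\cdot)^{1/2}\,s_{i,x}^*\,c_j(k)
\]
in the positions $((j,i,x),0)$, and zero elsewhere. For $u\in\ell^2(O)$, the component of $v_ju$ at $y\in O\cap V_i$ in the summand $(j,i)$ is
\[
\mu_i(y)^{1/2}s_i(y)^*\xi_yc_j(k)u\in\IC^{F_i^0}.
\]
Since $\sum_{i,y}\mu_i(y)\xi_y^2=1$, we have $v_j^*v_j=c_j(k)^2$. If the displayed component is nonzero, then $k>t_j-\gamma$ at some point of $S[y]$. Flatness then gives $\lambda_{j,i}(y)=1$. Hence $gv_j=t_jv_j$, and the algebraic hypotheses of Lemma~\ref{lem: absorption} hold with $a=k$ and $b=g$.

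For $T\in\F$, we have
\[
T_is_i(y)^*\xi_y-s_i(y)^*\xi_yT=\bigl(T_i-s_i(y)^*Ts_i(y)\bigr)s_i(y)^*\xi_y+s_i(y)^*[T,\xi_y].
\]
Multiply by $\mu_i(y)^{1/2}$ and take the $\ell^2$-sum over $(i,y)$. The first term contributes at most $\eta$, and the second at most $\kappa\eta$ by \eqref{eq: commutator}. As $\|[T,c_j(k)]\|\le\kappa\eta/\gamma$, we obtain $\|[\widehat T,v_j]\|\le(1+\kappa+\kappa/\gamma)\eta$.

\emph{Step 2: $k$ absorbs $g$.} Choose a continuous $f\colon[0,1]\to[0,1]$ with $|f(t)-t|\le1/m$ for all $t$, and $f(t)=t_l$ whenever $|t-t_l|\le6\gamma$. Let $1\le l\le j\le m$. Use that $k$ is layered at the height $t_l-3\gamma$, and restrict the moves to $C_{j,i}$. By the choice of $\delta$, this gives
\[
C_{j,i}\prec_{n,\delta}V_i\cap\{|k-t_l|<5\gamma\}.
\]
Apply Proposition~\ref{pro: matching} to all triples $(l,j,i)$ at once, using a cover of $G$ on whose members $\Sigma$ is trivial. Enlarge the resulting moves slightly to open bisections. Let $W_{l,j,i}$ be the union of the ranges belonging to $(l,j,i)$. We can keep these sets inside $V_i\cap\{|k-t_l|<5\gamma\}$, with all ranges disjoint and with $K$-separated union.

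On each bisection take a section of modulus one, multiply it by the square root of a member of a partition of unity for the domains, and add the results for each triple. This gives a contraction $w_{l,j,i}\in C_c(G;\Sigma)$ with range in $\ell^2(O\cap W_{l,j,i})$, such that $w_{l,j,i}^*w_{l,j,i}$ is a function on $X$ equal to $1$ on $C_{j,i}$.

Let $R_l\in B$ have the entries $s_{i,x}w_{l,j,i}$ in the positions $(0,(j,i,x))$ with $j\ge l$, and zero elsewhere. On such a summand $(j,i)$, it acts by
\[
u\mapsto\sum_{y\in O\cap W_{l,j,i}}s_i(y)\bigl((w_{l,j,i}\otimes1)u\bigr)(y).
\]
The isometries $s_i(y)$ that occur here, over all triples, have mutually orthogonal ranges, because the sets $S[y]$ are disjoint. Hence $R_l^*R_{l'}=0$ for $l\ne l'$, and $R_l^*R_l=\bigoplus_{j\ge l,\,i}w_{l,j,i}^*w_{l,j,i}\otimes1$. Moreover, $|k-t_l|\le6\gamma$ on $S[W_{l,j,i}]$, so $f(k)R_l=t_lR_l$.

Put $c(t)=\min\{1,mt\}$ and $v'_l=R_lc(g)$. Both $c(g)$ and $R_l^*R_l$ act as units on $(g-t_l)_+$. So the $v'_l$ satisfy the algebraic hypotheses of Lemma~\ref{lem: absorption} with $a=g$ and $b=f(k)$. The range of $c(g)$ involves only the coordinates in $F_i^1$, and $w_{l,j,i}\otimes1$ commutes with $1\otimes T_i$. By \eqref{eq: local} and the disjointness of the sets $S[y]$, we get $\|[\widehat T,R_l]c(g)\|\le\eta$. Together with \eqref{eq: commutator}, this yields $\|[\widehat T,v'_l]\|\le(1+\kappa m)\eta$.

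\emph{Conclusion.} For small $\eta$, Lemma~\ref{lem: absorption} gives unitaries $U_1,U_2$ commuting with every $\widehat T$ up to $1/(2m)$, with
\[
\|U_1^*(k+g)U_1-g\|\le2/m,\qquad\|U_2^*(g+f(k))U_2-f(k)\|\le2/m .
\]
Since $\|f(k)-k\|\le1/m$, the unitary $U=U_1^*U_2$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro: one color}]
For each $m>18$, choose $\eta$ as in Lemma~\ref{lem: equivalence} with $\kappa\sqrt\eta\le1/m$, and carry out the constructions above. We write $\approx$ when the norm of a difference is bounded by a function of $m$ alone that tends to $0$ as $m\to\infty$.

Put $\varepsilon_1=6/m$ and $r=\sqrt{3\varepsilon_1}$. Let $p_i$ be the spectral projection of $\beta_i$ for $[r,1]$, and put $\M=\bigoplus_ip_iM_{F_i}(\IC)p_i$. Define $\psi\colon A\to\M$ and $\varphi_0\colon\M\to B$ by
\[
\psi(a)=\bigl(p_i\beta_i^{1/2}a_i\beta_i^{1/2}p_i\bigr)_i,\qquad\varphi_0\bigl((x_i)_i\bigr)=0\oplus\bigoplus_{j,i}(t_j\lambda_{j,i}-r)_+\otimes x_i .
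\]
Both maps are c.p.c., $\varphi_0$ has order zero, and $\varphi_0\psi(T)\approx g^{1/2}\widehat Tg^{1/2}$ for $T\in\F$. The image of $\varphi_0$ is supported where $g\ge r^2=3\varepsilon_1$. Hence $U^*\varphi_0(\M)U$ lies in the hereditary subalgebra generated by $b=(U^*gU-2\varepsilon_1)_+$.

It remains to move this subalgebra into the corner $A=PBP$. We have $\|(1-P)U^*gU\|\le\varepsilon_1$. So the support projection $Q\in B^{**}$ of $b$ satisfies $\|(1-P)Q\|\le1/2$. For $y=Pb^{1/2}$, it follows that $\frac34b\le y^*y\le b$. Let $y=v|y|$ be the polar decomposition in $B^{**}$. Then $x\mapsto vxv^*$ is a $*$-isomorphism from $\overline{bBb}=\overline{y^*By}$ onto $\overline{yBy^*}\subseteq A$. Thus $\varphi=vU^*\varphi_0(\cdot)Uv^*$ is a c.p.c.\ order zero map from $\M$ to $A$.

Since $b\approx U^*gU\approx k=Pk$, we have $y\approx k^{1/2}$ and $|y|\approx U^*g^{1/2}U$. For $T\in\F$, we conclude that
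\[
\varphi\psi(T)\approx vU^*g^{1/2}\widehat Tg^{1/2}Uv^*\approx v|y|\widehat T|y|v^*=y\widehat Ty^*\approx k^{1/2}Tk^{1/2}\approx kT .
\]
Taking $m$ large makes the total error less than $\varepsilon$. The data $K,\eta,\gamma,n,\delta$ were chosen before $k$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec: proof}

We use the following facts from \cite[Section~2]{WZ10}. Nuclear dimension does not increase on passing to quotients or hereditary subalgebras, and it is unchanged by unitization. It equals $\dim Y$ for $C_0(Y)$ when $Y$ is second countable, and it is infinite for non-nuclear algebras.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
For the upper bound, suppose first that $X$ is compact. Let $\F\subseteq C_c(G;\Sigma)$ be a finite set of self-adjoint contractions, and let $\varepsilon>0$. Take $K,\eta,\gamma,n,\delta$ from Proposition~\ref{pro: one color} for $(\F,\varepsilon/2)$. Take $k$ from Proposition~\ref{pro: layered} for these data. Then $k$ is $1$-colorable and $1-k$ is $(e+1)$-colorable for $(\F,\varepsilon/2)$. Hence $1$ is $(e+2)$-colorable for $(\F,\varepsilon)$. Such contractions span a dense subspace of $A$, and the approximating maps have norm at most $e+2$. Therefore $\dimnuc A\le e+1$.

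If $X$ is not compact, add a point at infinity as a one-point orbit. The resulting groupoid $G^+$ is second countable, principal and \'etale. The twist extends to it, and the reduced algebras of $G^+$, twisted or not, are the unitizations of those of $G$ \cite{CDGHV}. An \'etale groupoid is amenable exactly when its reduced $C^*$-algebra is nuclear \cite[Theorem~5.6.18]{BO08}, so $G^+$ is amenable. With our convention, adding a point changes neither $\dim X$ nor $\dim\Xd$. The compact case applies.

For the lower bound, let $V\subseteq X$ be open, and let $Y_V$ be the set of $y\in V$ whose orbit meets $V$ only in $y$. It is closed in $V$ because $G$ is \'etale. In the representation on the orbit of $y\in Y_V$, the hereditary subalgebra generated by $C_0(V)$ acts on the line $\IC\delta_y$. These characters define a surjection of that subalgebra onto $C_0(Y_V)$, so $\dim Y_V\le\dimnuc C^*_r(G;\Sigma)$. As $V$ runs through a countable base, the $\sigma$-compact sets $Y_V$ have union $\Xd$. The countable closed sum theorem gives $\dim\Xd\le\dimnuc C^*_r(G;\Sigma)$.
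\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: ample}]
If $G$ is not amenable, then $C^*_r(G)$ is not nuclear. Suppose that $G$ is amenable. As above, we may assume that its unit space $X$ is compact. The functions in \eqref{eq: amenable} can then be taken locally constant.

Let $\F\subseteq C^*_r(G)$ be finite. By countably many successive enlargements, choose a countable family $\B$ of compact open bisections which contains $X$, is closed under products, inverses, intersections and differences, and satisfies:
\begin{enumerate}[(i)]
\item $\F$ lies in the closed span of the characteristic functions of members of $\B$;
\item each member disjoint from $X$ is a finite union of members with disjoint domain and range;
\item for each finite union $K$ of members and each rational $\varepsilon>0$, some linear combination of these characteristic functions is nonnegative and satisfies \eqref{eq: amenable}.
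\end{enumerate}
Let $H=\bigcup\B$, an open subgroupoid of $G$. Identify arrows of $H$ that belong to the same members of $\B$. The quotient $G'$ is a second countable Hausdorff ample groupoid, with the images of the members of $\B$ as a base. It is principal by (ii) and amenable by (iii).

The quotient map $H\to G'$ is proper and bijective on source fibers. So pulling back functions embeds $C^*_r(G')$ into $C^*_r(H)\subseteq C^*_r(G)$, and the image contains $\F$ by (i). By Theorem~\ref{thm: main}, this subalgebra has nuclear dimension at most one. Extending the maps into finite-dimensional algebras by Arveson's theorem, we get $\dimnuc C^*_r(G)\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: actions}]
The bounds follow from Theorem~\ref{thm: main} for the transformation groupoid. If the action is minimal, then $X$ has no isolated points and all orbits are dense, so $\Xd=\emptyset$. The crossed product is then simple, separable, unital and infinite-dimensional, with finite nuclear dimension. Hence it is $\mathcal Z$-stable \cite{Win12}. It satisfies the UCT, as does every separable nuclear $C^*$-algebra with a Cartan subalgebra \cite{BL17}. An amenable action of a non-amenable group has no invariant probability measure. In that case the crossed product has no trace, and it is purely infinite by \cite{Ror04}.
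\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: diagonal}]
A separable $C^*$-algebra with a $C^*$-diagonal $C_0(X)$ has the form $C^*_r(G;\Sigma)$, with $G$ second countable, principal and \'etale with unit space $X$ \cite{Kum86}. Nuclearity forces $G$ to be amenable \cite{Tak14}. If $X$ is finite-dimensional, then the nuclear dimension is finite by Theorem~\ref{thm: main}, and the UCT holds by \cite{BL17}. The other implication is \cite[Theorem~B]{ES26}.
\end{proof}

\begin{Rem}\label{rem: sharp}
Amenability is necessary in Theorem~\ref{thm: main}, since finite nuclear dimension implies nuclearity. Finite-dimensionality of $X$ cannot be omitted, even though $\dim X$ does not appear in the estimate. Indeed, Giol and Kerr \cite{GK10} constructed free minimal $\IZ$-actions whose crossed products are not $\mathcal Z$-stable, and these have $\Xd=\emptyset$. Nor can principality be weakened to topological principality. The translation action of $\bigoplus_{\IN}\IZ$ on its one-point compactification is topologically free, but its crossed product has $C(\mathbb T^{\IN})$ as a quotient.
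\end{Rem}

The lower bound in Theorem~\ref{thm: main} is attained when $G=X$. The upper bound is attained whenever $\dim\Xd=0$ and the algebra is not AF, for instance by the irrational rotation algebras. Our proof does not decide whether the upper bound can be attained when $\dim\Xd\ge1$.

\begin{Que}
In the setting of Theorem~\ref{thm: main}, does $\dimnuc C^*_r(G;\Sigma)=\dim\Xd$ hold whenever $\dim\Xd\ge1$?
\end{Que}

\end{document}
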